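\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{re}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Ort}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title[Foliations of spheres from octonion products]{Singular Riemannian
foliations of spheres beyond group actions and Clifford systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The orbits of a compact connected group of rotations foliate a round sphere
by equidistant submanifolds. The known inhomogeneous foliations with this
property come from Clifford systems, and a basic classification question is
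whether these two sources account for all closed singular Riemannian
foliations of spheres. We show that they do not.

Each bracketing of a product of $k\geq 3$ octonions defines such a foliation
of $S^{8k-1}$. It cannot be reached from homogeneous and Clifford foliations
by any sequence of joins, compositions, and quotients by isometries of the
leaf space. We also prove that bracketed products exhaust the
norm-multiplicative multilinear maps on $\RR^8$, up to orthogonal changes and
permutations of the variables, and that two bracketings give congruent
foliations only if they are equal or mirror images. This yields exponentially
many non-congruent foliations with one and the same leaf space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

Let a compact connected Lie group act orthogonally on a Euclidean space $V$.
Its orbits in the unit sphere $S(V)$ are submanifolds, and the distance from a
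point of one orbit to a second orbit does not depend on the point. The
following notion retains these two features and forgets the group.

\begin{de}\label{de:SRF}
A {\em closed singular Riemannian foliation} of $S(V)$, or {\em foliation} for
short, is a partition $\cF$ into compact connected submanifolds, the {\em
leaves}, such that
\begin{enumerate}
\item $d(p,L')=d(L,L')$ for all leaves $L,L'$ and all $p\in L$; and
\item every vector tangent to a leaf is a value of a smooth vector field that
is tangent to all leaves.
\end{enumerate}
\end{de}

We extend $\cF$ to $V$ by homotheties. Distances between leaves turn
$S(V)/\cF$ into a metric space, and $V/\cF$ is the Euclidean cone over it. Two
foliations are {\em congruent} if a linear isometry maps one to the other. A
foliation by orbits as above is called {\em homogeneous}.

There are three familiar ways to make new foliations from old ones. The {\em
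join} of foliations on nonzero spaces $W_1,W_2$ is the foliation of
$W_1\oplus W_2$ by products of leaves. Next, a {\em Clifford system} on
$\RR^{2l}$ is a family of symmetric matrices $P_0,\ldots,P_m$, where $m\geq1$,
with $P_iP_j+P_jP_i=2\delta_{ij}I$. It defines a map
\[
\pi_P:S^{2l-1}\to\RR^{m+1},\qquad
x\mapsto(\langle P_0x,x\rangle,\ldots,\langle P_mx,x\rangle).
\]
Radeschi \cite{Rad14} discovered that a foliation of $S^m$, extended to
$\RR^{m+1}$, pulls back along $\pi_P$ to a foliation of $S^{2l-1}$; we pass to
connected components where necessary. The result is a {\em composed}
foliation, and a {\em Clifford} foliation if one starts from the foliation by
points. Finally, we call $\cF$ an {\em isometric quotient} of $\cG$ if the
leaves of $\cF$ are the preimages of the orbits of a group of isometries of
$S(V)/\cG$. These isometries need not lift to $V$.

\begin{de}\label{de:Standard}
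A foliation is {\em standard} if it arises from foliations by points through
finitely many joins, compositions with Clifford systems, and isometric
quotients.
\end{de}

Homogeneous and Clifford foliations are standard, and so is every closed
foliation of a round sphere that we know of in the literature. This has left
open the possibility of a very short classification, in which every foliation
is homogeneous, composed, or a join; see \cite{Rad14,GR16,LR18,MR20a} for work
on the classification problem. We rule this out, together with the weaker
statement that every foliation is standard. Our examples come from the algebra
$\OO$ of octonions.

\begin{de}\label{de:Normed}
A {\em normed product} with $k$ factors is an $\RR$-multilinear map
$\Phi:\OO^k\to\OO$ with $|\Phi(x_1,\ldots,x_k)|=|x_1|\cdots|x_k|$. We write
$\cF_\Phi$ for the partition of $\OO^k$, and of its unit sphere, into the
fibres of
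\[
x\mapsto(|x_1|,\ldots,|x_k|,\Phi(x)).
\]
\end{de}

The obvious normed products are the {\em bracketings} of $x_1x_2\cdots x_k$,
such as $(x_1(x_2x_3))x_4$. The {\em mirror image} of a bracketing is obtained
by reflecting its pattern of parentheses; in this example it is
$x_1((x_2x_3)x_4)$.

\begin{thm}[Main Theorem]
Let $k\geq3$.
\begin{enumerate}
\item For each bracketing $\tau$ with $k$ factors, $\cF_\tau$ is a closed
singular Riemannian foliation of $S^{8k-1}$ of codimension $k+6$. Up to
isometry, its leaf space depends only on $k$.
\item The foliation $\cF_\tau$ is not standard. It is not homogeneous, not
composed, and not a join.
\item For each normed product $\Phi$ with $k$ factors, $\cF_\Phi$ is congruent
to some $\cF_\tau$.
\item Two bracketings give congruent foliations if and only if they are equal
or mirror images.
\end{enumerate}
\end{thm}

\begin{table}[h]
\begin{tabular}{|c||c|c|c|c|}
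\hline
$k$ & sphere & generic leaf & codimension & congruence classes\\
\hline\hline
$3$ & $S^{23}$ & $(S^7)^2$ & $9$ & $1$\\
$4$ & $S^{31}$ & $(S^7)^3$ & $10$ & $3$\\
$5$ & $S^{39}$ & $(S^7)^4$ & $11$ & $7$\\
$6$ & $S^{47}$ & $(S^7)^5$ & $12$ & $22$\\
\hline
\end{tabular}
\end{table}

\begin{re}
We add a few comments.
\begin{enumerate}
\item The smallest example is the partition of $S^{23}\subseteq\OO^3$ by the
values of $|x|$, $|y|$, $|z|$ and $(xy)z$.
\item The bound $k\geq3$ is needed. For $k=2$ the construction gives the
octonionic Hopf fibration, which is a Clifford foliation.
\item Non-associativity is needed too. Over the complex numbers or the
quaternions the same recipe gives the orbits of the action
\[
x\mapsto(x_1g_1^{-1},\ g_1x_2g_2^{-1},\ \ldots,\ g_{k-1}x_k),\qquad |g_i|=1.
\]
\item Let $c_n=\frac1{n+1}\binom{2n}{n}$. There are $c_{k-1}$ bracketings, so
the number of congruence classes is $c_{k-1}/2$ for odd $k$ and
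$(c_{k-1}+c_{k/2-1})/2$ for even $k$. It has order of growth $4^kk^{-3/2}$.
\end{enumerate}
\end{re}

Section~\ref{sec:Background} recalls what we need about foliations and
octonions and reviews earlier work. Section~\ref{sec:Bracketings} deals with
bracketings and proves parts (1) and (2). Section~\ref{sec:Normed} classifies
normed products, first with three factors and then with more, and proves parts
(3) and (4). Some questions that we leave open are in
Section~\ref{sec:Concluding}.

\section{Background}\label{sec:Background}

Singular Riemannian foliations are usually defined through geodesics
\cite{Mol88}. It is well known that closed leaves are then equidistant. We
include the converse, so that our examples are seen to satisfy the usual
definition.

\begin{prop}
In a foliation as in Definition~\ref{de:SRF}, a geodesic that is perpendicular
to one leaf is perpendicular to all leaves that it meets.
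\end{prop}

\begin{proof}
Consider the set of $t$ for which the geodesic $\gamma$ is perpendicular to
the leaf $L_t$ through $\gamma(t)$. It is closed by condition (2). If it
contains $s$, then for $t$ near $s$ the point of $L_s$ nearest to $\gamma(t)$
is $\gamma(s)$. By condition (1), the segment between these two points
realises $d(L_s,L_t)$, so it is perpendicular to $L_t$. Hence the set is also
open.
\end{proof}

Write $L_a$ and $R_a$ for left and right multiplication by $a\in\OO$. Then
$L_a^T=L_{\bar a}$ and $L_a^TL_b+L_b^TL_a=2\langle a,b\rangle I$, and likewise
for right multiplications. The following facts are classical; see
\cite[Chapters 6 and 8]{CS03}.

\begin{prop}\label{prop:Octonions}
\mbox{}
\begin{enumerate}
\item (Hurwitz) An eight-dimensional real algebra with a unit and a
multiplicative Euclidean norm is isometrically isomorphic to $\OO$.
\item (Triality) For $\alpha\in\SO(8)$ there are $\alpha_1,\alpha_2\in\SO(8)$
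with $\alpha(xy)=\alpha_1(x)\alpha_2(y)$. For $C\in\so(8)$ there are
$C_1,C_2\in\so(8)$, depending linearly on $C$, with $C(xy)=(C_1x)y+x(C_2y)$.
\item The maps $L_a$ with $|a|=1$ generate the group $\SO(8)$.
\item If $a(xy)=(ax)y$ for all $x,y\in\OO$, then $a$ is real.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:Binary}
Let $B$ be a normed product with two factors and let $|w|=1$. Then
$B(x,y)=\alpha(\beta(x)\gamma(y))$ for some $\alpha,\beta,\gamma\in\Ort(8)$
with $\alpha(1)=w$. Moreover, $B$ can be written as $\beta'(x)\gamma'(y)$ or
as $\gamma'(y)\beta'(x)$ with $\beta',\gamma'\in\Ort(8)$.
\end{prop}

\begin{proof}
Choose unit vectors with $B(x_0,y_0)=w$. The maps $f=B(\cdot,y_0)$ and
$g=B(x_0,\cdot)$ are orthogonal, and the product $B(f^{-1}a,g^{-1}b)$ has unit
$w$. Hurwitz's theorem gives the first statement. If $\det\alpha=1$, then
triality gives the second. Otherwise $\alpha(z)=\alpha'(\bar z)$ with
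$\alpha'\in\SO(8)$, and we first use $\overline{ab}=\bar b\bar a$.
\end{proof}

\bigskip

Several classes of foliations of spheres have been classified. In codimension
one they are the isoparametric families, and the inhomogeneous ones come from
Clifford systems \cite{FKM81}; see \cite{Chi20} for the final step of that
classification. Irreducible isoparametric foliations of higher codimension are
homogeneous \cite{Tho91}. Foliations whose leaves all have the same dimension
are homogeneous, apart from the octonionic Hopf fibration \cite{GG88,LW16}.
Foliations with leaves of dimension at most three are homogeneous as well
\cite{Rad12}. The homogeneous members of Radeschi's family are determined in
\cite{Rad14,GR16}.

There is also an algebraic side. Call a polynomial {\em basic} if it is
constant on the leaves. The basic polynomials form a finitely generated
algebra that separates the leaves \cite{LR18}. This algebra is {\em
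Laplacian}: it contains $|x|^2$ and is stable under $\Delta$. Conversely, by
\cite{MR20b,MR23}, the common level sets of a Laplacian algebra are
equidistant, possibly disconnected submanifolds, and every polynomial constant
on them lies in the algebra. Mendes and Radeschi \cite{MR20a} proved that a
foliation whose basic algebra is generated in degree two is a join of Clifford
foliations and homogeneous ones. We will see in Remark~\ref{re:Laplacian} that
non-standard foliations occur as soon as generators of degree three are
allowed.

Normed products themselves are not new. McCrimmon \cite{McC83} classified
those with three factors, and we use his theorem in Section~\ref{sec:Normed}.
Baird and Ou \cite{BO97} constructed harmonic maps and harmonic morphisms from
multilinear norm-preserving maps; theirs is the closest earlier construction
known to us. The inhomogeneity of the octonionic Hopf fibration is classical
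\cite{GWZ86}, as is the idea of testing homogeneity by holonomy; see
\cite{GW07}. Section~\ref{sec:Quotients} uses a metric version of that idea.

\section{Bracketed products}\label{sec:Bracketings}

Throughout this section $\tau$ is a bracketing with $k\geq3$ factors, and
$V=\OO^k=V_1\oplus\cdots\oplus V_k$. Put $M=(S^7)^k$. For
$r\in\RR_{\geq0}^k$ and $u\in M$, write $ru=(r_1u_1,\ldots,r_ku_k)$. We will
often use the following observation: if all variables but one are fixed at unit
vectors, then $\tau$ is an orthogonal map in the remaining one.

There are two kinds of leaves. If all $r_i$ are positive and $w\in S^7$, then
we have the {\em regular} leaf
\[
L(r,w)=\{ru\mid u\in M,\ \tau(u)=w\}.
\]
Solving for $u_k$ shows that it is a submanifold diffeomorphic to
$(S^7)^{k-1}$. If some $r_i$ is zero, then $\tau$ vanishes at $ru$, and the
leaf through $ru$ is the full product of spheres $rM$. We call these leaves
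{\em singular}. All leaves are compact and connected.

\subsection{Equidistance}

\begin{lm}\label{lm:Distance}
Let $p=ru$, and let $L$ be the leaf through $sv$, where $u,v\in M$. If one of
the numbers $r_i,s_i$ is zero, then $d(p,L)^2=\sum_i(r_i-s_i)^2$. Otherwise,
let $\theta\in[0,\pi]$ be the angle between $\tau(u)$ and $\tau(v)$. Then
\[
d(p,L)^2=\min\Big\{\sum_i(r_i^2+s_i^2-2r_is_i\cos\theta_i)\ \Big|\
\theta_i\geq0,\ \sum_i\theta_i=\theta\Big\}.
\]
\end{lm}

\begin{proof}
Since $L\subseteq sM$, we always have $d(p,L)^2\geq\sum_i(r_i-s_i)^2$. If some
$s_j$ is zero, then $su\in L$ attains this bound. If all $s_i$ are positive
and $r_j=0$, then we may change $u_j$ without changing $p$. We do this so that
$\tau(u)=\tau(v)$, and again $su\in L$ attains the bound.

Now let all radii be positive, and take $su'\in L$. If $\varphi_i$ is the
angle between $u_i$ and $u_i'$, then
\[
|p-su'|^2=\sum_i(r_i^2+s_i^2-2r_is_i\cos\varphi_i).
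\]
Replace the entries of $u$ by those of $u'$ one at a time. Step $i$ moves the
value of $\tau$ through the angle $\varphi_i$, so $\sum_i\varphi_i\geq\theta$.
Decreasing the $\varphi_i$ decreases the sum above, which proves the
inequality $\geq$.

For the opposite inequality, cut a shortest arc from $\tau(u)$ to $\tau(v)$
into pieces of lengths $\theta_1,\ldots,\theta_k$. For $i=1,\ldots,k$ in turn,
change the $i$-th entry so that the value of $\tau$ advances along the $i$-th
piece. That entry moves through the angle $\theta_i$, and we end at a point
$u'$ with $su'\in L$.
\end{proof}

\subsection{Vector fields}

Near a singular leaf we must be able to rotate the nonzero variables at will,
and to compensate smoothly in the variables that vanish. Triality makes this
possible.

\begin{lm}\label{lm:Fields}
Let $\sigma$ be a bracketing with any number of factors, and split its indices
into sets $I$ and $J$ with $J\neq\emptyset$. Suppose that we are given
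$C\in\so(8)$ and, for $i\in I$, vectors $x_i\neq0$ and $\xi_i\perp x_i$. Then
there are $A_j\in\so(8)$ for $j\in J$, depending smoothly on these data, with
the following property. For all $(x_j)_{j\in J}$, setting $\xi_j=A_jx_j$ gives
\[
d\sigma_x(\xi)=C\sigma(x).
\]
\end{lm}

\begin{proof}
For one factor take $A_1=C$. Otherwise write $\sigma=\sigma_1\sigma_2$ and use
induction. If both factors involve indices from $J$, then take $C_1,C_2$ from
Proposition~\ref{prop:Octonions}(2), and apply the lemma to $(\sigma_1,C_1)$
and $(\sigma_2,C_2)$.

Suppose that only $\sigma_2$ involves indices from $J$. Then $a=\sigma_1(x)$
and $b=(d\sigma_1)_x(\xi)$ are determined by the data. We have $a\neq0$, and
$b\perp a$ because the norm is multiplicative. Therefore
\[
C_2=L_a^{-1}(CL_a-L_b)=|a|^{-2}(L_a^TCL_a-L_a^TL_b)
\]
is skew-symmetric. Applying the lemma to $(\sigma_2,C_2)$, we obtain
\[
d\sigma_x(\xi)=b\,\sigma_2(x)+a\,(C_2\sigma_2(x))=C(a\,\sigma_2(x)).
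\]
The remaining case is the same with right multiplications.
\end{proof}

\begin{proof}[Proof of part (1) of the Main Theorem]
By Lemma~\ref{lm:Distance}, the distance $d(p,L)$ depends on $p$ only through
its leaf. On the unit sphere, spherical distance is an increasing function of
Euclidean distance, so condition (1) of Definition~\ref{de:SRF} holds. In
terms of the radii and the angle $\theta$, the formulas do not involve $\tau$.
Hence neither does the leaf space.

On the open set where all $x_i$ are nonzero, the leaves are the fibres of a
submersion onto $\RR_{>0}^k\times S^7$. So condition (2) holds at these points.
Let $p$ lie on a singular leaf, put $J=\{j\mid p_j=0\}$, and let $I$ be the
complement. Choose any constant matrices $A_i\in\so(8)$ for $i\in I$, and
apply Lemma~\ref{lm:Fields} with $\xi_i=A_ix_i$ and $C=0$. This gives a smooth
vector field $\xi$ near $p$ that annihilates $\tau$ and all $|x_i|^2$. Its
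flow preserves the leaves, so it is tangent to them. The vectors $\xi(p)$
obtained in this way fill the tangent space of the leaf, and a cut-off
function makes $\xi$ global.

Finally, regular leaves have codimension $(8k-1)-7(k-1)=k+6$ in the sphere.
\end{proof}

\begin{re}\label{re:Laplacian}
Put $\rho_i=|x_i|^2$, and let $f_1,\ldots,f_8$ be the components of $\tau$.
Then $\Delta\rho_i=16$ and $\Delta f_a=0$, while
\[
\langle\nabla\rho_i,\nabla\rho_j\rangle=4\delta_{ij}\rho_i,\quad
\langle\nabla\rho_i,\nabla f_a\rangle=2f_a,\quad
\langle\nabla f_a,\nabla f_b\rangle=\delta_{ab}\sum_i\prod_{j\neq i}\rho_j.
\]
So these polynomials generate a Laplacian algebra, which by \cite{MR23} is the
whole basic algebra of $\cF_\tau$. For $k=3$ the generators are three quadrics
and eight cubics. We will not use this below.
\end{re}

\subsection{Joins and composed foliations}

\begin{lm}\label{lm:Quadrics}
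The basic quadratic forms of $\cF_\tau$ are the forms $\sum_ic_i|x_i|^2$.
\end{lm}

\begin{proof}
As $k\geq3$, all leaves in $V_i\oplus V_j$ are singular. So the restriction of
a basic quadratic form to this subspace is invariant under
$\Ort(8)\times\Ort(8)$.
\end{proof}

\begin{prop}\label{prop:NotJoin}
The foliation $\cF_\tau$ is neither a join nor composed.
\end{prop}

\begin{proof}
Suppose that it is a join along $V=W_1\oplus W_2$. The squared norm of the
projection to $W_1$ is then basic. By Lemma~\ref{lm:Quadrics}, both $W_1$ and
$W_2$ are sums of some of the $V_i$. Hence the leaves in $W_1$ and in $W_2$
are singular, and their products are the sets $rM$. But a regular leaf is not
of this form.

Suppose that $\cF_\tau$ is composed, with Clifford system $P_0,\ldots,P_m$.
The matrix $P_1$ interchanges the two eigenspaces of $P_0$, so the
$1$-eigenspace $E$ has dimension $4k$. On $S(E)$ the map $\pi_P$ takes the
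constant value $(1,0,\ldots,0)$, so $S(E)$ lies in a single leaf. Thus each
$|x_i|$ is constant on $S(E)$, and one of these constants is positive. The
corresponding projection $E\to V_i$ is injective. This gives $4k\leq8$, a
contradiction.
\end{proof}

\subsection{Isometric quotients}\label{sec:Quotients}

Suppose that $\cF_\tau$ is an isometric quotient of a foliation $\cG$, by a
group $H$. Extend the action of $H$ to the cone $V/\cG$, and let
$\pi:V\to V/\cG$ be the projection. For $h\in H$, consider the closed relation
\[
\Gamma_h=\{(p,q)\in V\times V\mid\pi(q)=h\pi(p)\}.
\]
Two points lie on the same leaf of $\cF_\tau$ if and only if they are related
by some $\Gamma_h$.

For $w\in S^7$, define the {\em move} $m_i^w:M\to M$ as the map that replaces
the $i$-th entry by the unique unit vector for which $\tau$ takes the value
$w$.

\begin{lm}\label{lm:Moves}
Let $u,v\in M$ and $h\in H$.
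\begin{enumerate}
\item Whether $(ru,rv)\in\Gamma_h$ does not depend on $r\in\RR_{>0}^k$.
\item If $(u,v)\in\Gamma_h$, then $(m_i^wu,m_i^wv)\in\Gamma_h$ for all $i$ and
$w$.
\end{enumerate}
\end{lm}

\begin{proof}
We start with a statement about nearest points.

\emph{Claim.} Let $(p,q)\in\Gamma_h$, let $L$ be a leaf of $\cF_\tau$, and let
$p'$ be a point of $L$ nearest to $p$. Then there is a point $q'$ of $L$
nearest to $q$ with $(p',q')\in\Gamma_h$.

\emph{Proof of claim.} The $\cG$-leaf $h\pi(p')$ is contained in $L$. Since
the leaves of $\cG$ are compact and equidistant, it contains a point $q'$ with
\[
|q-q'|=d(h\pi(p),h\pi(p'))=d(\pi(p),\pi(p'))\leq|p-p'|=d(p,L)=d(q,L).
\]
This proves the claim.

For (1), let $(ru,rv)\in\Gamma_h$, so that $\tau(u)=\tau(v)$, and let
$s\in\RR_{>0}^k$. The only point of $L(s,\tau(u))$ nearest to $ru$ is $su$,
and the only one nearest to $rv$ is $sv$. By the claim,
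$(su,sv)\in\Gamma_h$.

For (2), let $r$ have $i$-th entry $\epsilon>0$ and all other entries $1$. By
(1) and the claim, there is a pair $(u^\epsilon,v^\epsilon)\in\Gamma_h$ in
$M\times M$ such that $ru^\epsilon$ and $rv^\epsilon$ are points of $L(r,w)$
nearest to $ru$ and to $rv$, respectively. In particular,
\[
|ru-ru^\epsilon|\leq|ru-r\,m_i^wu|\leq2\epsilon.
\]
So $u_j^\epsilon\to u_j$ for all $j\neq i$ as $\epsilon\to0$. Since
$\tau(u^\epsilon)=w$, it follows that $u^\epsilon\to m_i^wu$. In the same way
$v^\epsilon\to m_i^wv$. Now use that $\Gamma_h$ is closed.
\end{proof}

\begin{prop}\label{prop:NotQuotient}
If $\cF_\tau$ is an isometric quotient of $\cG$, then $\cG=\cF_\tau$.
\end{prop}

\begin{proof}
We must show that $\pi$ is constant on each leaf of $\cF_\tau$. We first treat
a leaf $L=\{u\in M\mid\tau(u)=w\}$. Let $q,q'\in L$ agree outside two
positions $i,j$, and let $\Sigma$ be the set of all points of $L$ that agree
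with $q$ outside these positions.

With the other entries fixed, $\tau$ is a normed product of $u_i$ and $u_j$.
By Proposition~\ref{prop:Binary} it equals $\alpha(xy)$, where
$x=\beta(u_i)$, $y=\gamma(u_j)$, and $\alpha(1)=w$. In these coordinates
\[
\Sigma=\{(x,\bar x)\mid x\in S^7\}.
\]
Let $|a|=1$. As $(ax)\bar x=a$, the move $m_i^{\alpha(a)}$ sends $(x,\bar x)$
to $(ax,\bar x)$. The move $m_j^w$ then sends this point to
$(ax,\overline{ax})$. So the two moves together act on $\Sigma\cong S^7$ as
$L_a$. By Proposition~\ref{prop:Octonions}(3), every rotation of $\Sigma$ is
induced by a finite sequence of moves.

Choose a rotation of $\Sigma$ that takes $q$ to $q'$ and fixes some point
$p\in\Sigma$; a rotation in a plane containing $q$ and $q'$ will do. Choose
$h\in H$ with $(p,q)\in\Gamma_h$. Lemma~\ref{lm:Moves}(2) yields
$(p,q')\in\Gamma_h$, and therefore
\[
\pi(q')=h\pi(p)=\pi(q).
\]
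Any two points of $L$ are connected by $k-1$ steps of this kind: correct the
entries $1,\ldots,k-1$ in turn, each time adjusting entry $k$. Hence $\pi$ is
constant on $L$. By Lemma~\ref{lm:Moves}(1) with $h=1$, it is constant on
every regular leaf.

Finally, let $p,q$ lie on the same singular leaf, and choose points $p_n\to p$
on regular leaves $L_n$. By equidistance there are $q_n\in L_n$ with
$|q-q_n|\leq|p-p_n|$. Then $\pi(p_n)=\pi(q_n)$, and in the limit
$\pi(p)=\pi(q)$.
\end{proof}

\begin{proof}[Proof of part (2) of the Main Theorem]
A homogeneous foliation is an isometric quotient of the foliation by points.
So $\cF_\tau$ is not homogeneous, by Proposition~\ref{prop:NotQuotient}. By
Proposition~\ref{prop:NotJoin} it is neither a join nor composed.

Suppose that it is standard, and construct it with as few operations as
possible. At least one is needed, and the last one must be an isometric
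quotient. By Proposition~\ref{prop:NotQuotient} that operation changes
nothing, which contradicts minimality.
\end{proof}

\section{General normed products}\label{sec:Normed}

We now show that Definition~\ref{de:Normed} produces no further foliations,
and we tell the $\cF_\tau$ apart. Both tasks reduce to products with three
factors.

\subsection{Three factors}

For a trilinear map $\Phi(x,y,z)$ on $\OO$, let $\rk(x,y)$ be the dimension of
the span of all the linear maps $\Phi(x,y,\cdot)$. Define $\rk(y,z)$ and
$\rk(x,z)$ in the same manner. These numbers are unchanged by invertible
linear substitutions in the individual variables and in the value.

\begin{lm}\label{lm:Ranks}
For the product $(xy)z$ we have
\[
\rk(x,y)=8,\qquad 9\leq\rk(y,z)\leq29,\qquad \rk(x,z)\geq36.
\]
For $x(yz)$ the same holds with $x$ and $z$ interchanged.
\end{lm}

\begin{proof}
The maps $L_{xy}$ span a space of dimension $8$.

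The symmetric part of $R_zR_y$ is scalar, so $\rk(y,z)\leq1+28$. The span of
these maps contains all $R_a$. If it had dimension $8$, then evaluation at $1$
would give $R_zR_y=R_{yz}$, and $\OO$ would be associative.

The span of the maps $R_zL_x$ contains, for each $a$, the map
\[
y\mapsto aya=(2aa^T-|a|^2I)\bar y.
\]
The matrices $aa^T$ span the $36$-dimensional space of symmetric matrices, on
which $S\mapsto2S-(\operatorname{tr}S)I$ is invertible. Hence
$\rk(x,z)\geq36$.

The statement about $x(yz)$ follows by conjugation.
\end{proof}

We quote the octonion case of McCrimmon's classification.

\begin{thm}[\cite{McC83}]\label{thm:McCrimmon}
After a permutation of the variables and invertible linear substitutions in
each variable and in the value, every normed product with three factors
becomes $(xy)z$ or $x(yz)$.
\end{thm}

\subsection{More factors}

Let $\Phi$ be a normed product with $k\geq3$ factors. If all variables other
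than $x_i,x_j$ are fixed at unit vectors, then $\Phi$ induces a surjective
linear map $\OO\otimes\OO\to\OO$. Let $K_{ij}$ be its kernel, regarded as a
function of the fixed variables. Note that two normed products of $x_i,x_j$
with the same kernel differ by an orthogonal transformation of the value.

For distinct $i,j,l$, write $ij|l$ if $K_{ij}$ is independent of $x_l$,
whatever the values of the other variables. This relation is symmetric in $i$
and $j$.

\begin{lm}\label{lm:Trichotomy}
Exactly one of $ij|l$, $il|j$ and $jl|i$ holds.
\end{lm}

\begin{proof}
Fix the other $k-3$ variables at unit vectors. In the resulting product with
three factors, $\rk(x_i,x_j)$ is the codimension of the intersection of the
spaces $K_{ij}$ over all unit $x_l$. So it equals $8$ precisely when $K_{ij}$
does not depend on $x_l$. By Theorem~\ref{thm:McCrimmon} and
Lemma~\ref{lm:Ranks}, this happens for exactly one of the three pairs. The
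three possibilities partition the connected space $(S^7)^{k-3}$ into closed
sets, so only one of them occurs.
\end{proof}

\begin{lm}\label{lm:Rule}
Let $i,j,l,m$ be distinct. If $ij|l$ and $jl|m$, then $ij|m$.
\end{lm}

\begin{proof}
Fix all other variables at unit vectors, and write $(x,y,z,t)$ for
$(x_i,x_j,x_l,x_m)$. Take unit vectors $t,t'$. As $ij|l$, there are normed
products $P,B,P',B'$ with two factors such that
\[
\Phi(x,y,z,t)=P(B(x,y),z),\qquad\Phi(x,y,z,t')=P'(B'(x,y),z).
\]
As $jl|m$, for each unit $x$ there is a unique $h_x\in\Ort(8)$ with
\[
\Phi(x,y,z,t)=h_x\Phi(x,y,z,t')\qquad\text{for all }y,z.
\]
It depends continuously on $x$, and it suffices to prove that it is constant.

With $g_x=B(x,\cdot)\circ B'(x,\cdot)^{-1}$ we have $h_xP'(v,z)=P(g_xv,z)$ for
all $v,z$. Fix a unit vector $e$, and put $h=h_e^{-1}h_x$ and
$g=g_e^{-1}g_x$. Then
\[
hP'(v,z)=P'(gv,z).
\]
By Proposition~\ref{prop:Binary}, suitable conjugates $\tilde h,\tilde g$ of
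$h,g$ in $\Ort(8)$ satisfy $\tilde h(vz)=\tilde g(v)z$. Taking $z=1$ and then
$v=1$ gives $\tilde h=\tilde g=L_a$ for a unit octonion $a$. Thus
$a(vz)=(av)z$ for all $v,z$, and $a=\pm1$ by
Proposition~\ref{prop:Octonions}(4). So $h_x=\pm h_e$, and the sign is $+$
because $S^7$ is connected.
\end{proof}

What remains is to recover a rooted tree from its triples, a familiar
procedure \cite{ASSU81}.

\begin{prop}\label{prop:Classification}
Every normed product with $k\geq2$ factors has the form
\[
\Phi(x)=\tau(\beta_1x_{\nu(1)},\ldots,\beta_kx_{\nu(k)})
\]
for a bracketing $\tau$, a permutation $\nu$, and
$\beta_1,\ldots,\beta_k\in\Ort(8)$.
\end{prop}

\begin{proof}
The case $k=2$ is Proposition~\ref{prop:Binary}. For $k\geq3$, let $N(i,j)$ be
the set of $l\notin\{i,j\}$ for which $ij|l$ fails, and choose $i\neq j$ with
$N(i,j)$ of minimal size.

Suppose that $l\in N(i,j)$. By Lemma~\ref{lm:Trichotomy} we may assume $li|j$,
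after interchanging $i$ and $j$ if necessary. Then $j\notin N(l,i)$. For each
$m\notin N(i,j)\cup\{i,j\}$ we have $li|j$ and $ij|m$, and hence $li|m$ by
Lemma~\ref{lm:Rule}. Therefore $N(l,i)\subseteq N(i,j)\setminus\{l\}$, against
minimality.

So $N(i,j)$ is empty, and $K_{ij}$ is constant. This means that $\Phi$ arises
by substituting a normed product $B(x_i,x_j)$ for one variable of a normed
product $\Psi$ with $k-1$ factors. By induction, $\Psi$ has the required form.
If $\beta$ is the orthogonal map acting on the substituted variable, then we
finish by applying Proposition~\ref{prop:Binary} to $\beta\circ B$.
\end{proof}

\begin{proof}[Proof of part (3) of the Main Theorem]
In the notation of Proposition~\ref{prop:Classification}, the linear isometry
$x\mapsto(\beta_1x_{\nu(1)},\ldots,\beta_kx_{\nu(k)})$ maps $\cF_\Phi$ to
$\cF_\tau$.
\end{proof}

\subsection{Congruence}

\begin{lm}\label{lm:Congruence}
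If $\sigma,\tau$ are bracketings with $k\geq3$ factors and $\cF_\sigma$ is
congruent to $\cF_\tau$, then
\begin{equation}\label{eq:Equivalent}
\sigma(x)=\alpha\,\tau(\beta_1x_{\nu(1)},\ldots,\beta_kx_{\nu(k)})
\end{equation}
for a permutation $\nu$ and $\alpha,\beta_1,\ldots,\beta_k\in\Ort(8)$.
\end{lm}

\begin{proof}
A congruence $g$ from $\cF_\sigma$ to $\cF_\tau$ preserves the space of
quadratic forms in Lemma~\ref{lm:Quadrics}, and hence permutes the subspaces
$V_i$. So $\tau\circ g$ is a normed product that has the same fibres on $M$ as
$\sigma$. Thus $\sigma=\alpha\circ\tau\circ g$ on $M$ for some map
$\alpha:S^7\to S^7$. Fixing all variables but one shows that $\alpha$ is
orthogonal. The identity extends from $M$ to $V$ by multilinearity.
\end{proof}

\begin{proof}[Proof of part (4) of the Main Theorem]
The mirror image of $\tau$ is the map
$\overline{\tau(\bar x_k,\ldots,\bar x_1)}$, so mirror images give congruent
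foliations.

Conversely, assume \eqref{eq:Equivalent}. Take $i<j<l$ and fix the remaining
variables of $\tau$ at unit vectors. If they are all $1$, then we get
$(x_ix_j)x_l$ or $x_i(x_jx_l)$; call this the {\em induced} bracketing. For
other values, the same expression is modified by products of maps $L_a,R_a$
with $|a|=1$. These act on the three variables, on the inner product of two of
them, and on the final value. They lie in $\SO(8)$, so by triality the one
acting on the inner pair can be transferred to the two variables in it. Hence
the three ranks are always those of the induced bracketing.

By Lemma~\ref{lm:Ranks}, the pair of largest rank is the outer pair $\{i,l\}$,
and the pair of smallest rank is the one that is multiplied first. The same
holds for $\sigma$. So \eqref{eq:Equivalent} implies that $\nu$ preserves
betweenness in $\{1,\ldots,k\}$, and is therefore the identity or the
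reversal. Replacing $\tau$ by its mirror image if necessary, we may assume
that it is the identity. Then $\sigma$ and $\tau$ induce the same bracketing
on every triple.

These triples determine a bracketing. Indeed, for $1<j<k$ the variable $x_j$
lies in the left factor of the outermost multiplication if and only if the
induced bracketing on $1,j,k$ is $(x_1x_j)x_k$. Now apply induction to the two
factors. Hence $\sigma=\tau$.
\end{proof}

\section{Concluding remarks}\label{sec:Concluding}

Any classification of closed singular Riemannian foliations of spheres must
accommodate the foliations $\cF_\tau$ alongside the standard ones. We end with
three questions about what else it might contain.

First, call a foliation {\em irreducible} if its only basic quadratic forms
are the multiples of $|x|^2$. Like Clifford foliations, our examples are not
irreducible in this sense. Is every irreducible foliation homogeneous or
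composed? Connectedness of the leaves matters here. By
Lemma~\ref{lm:Distance}, permutations of the radii are isometries of the leaf
space of $\cF_\tau$. Merging leaves along them gives an irreducible
equidistant partition with disconnected leaves.

Second, the leaf space of $\cF_\tau$ does not remember $\tau$. Is every
foliation of $S^{8k-1}$ with this leaf space congruent to some $\cF_\tau$? By
Proposition~\ref{prop:Classification}, it would suffice to recover a normed
product from the basic polynomials.

Third, our smallest example has codimension $9$ in $S^{23}$. We do not know
the least dimension of a sphere with a non-standard foliation, nor the least
codimension that such a foliation can have.

\begin{thebibliography}{ASSU81}

\bibitem[ASSU81]{ASSU81}
A.~V. Aho, Y.~Sagiv, T.~G. Szymanski, and J.~D. Ullman, \emph{Inferring a tree
from lowest common ancestors with an application to the optimization of
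relational expressions}, SIAM J. Comput. \textbf{10} (1981).

\bibitem[BO97]{BO97}
P.~Baird and Y.-L. Ou, \emph{Harmonic maps and morphisms from multilinear
norm-preserving mappings}, Internat. J. Math. \textbf{8} (1997).

\bibitem[Chi20]{Chi20}
Q.-S. Chi, \emph{Isoparametric hypersurfaces with four principal curvatures,
IV}, J. Differential Geom. \textbf{115} (2020).

\bibitem[CS03]{CS03}
J.~H. Conway and D.~A. Smith, \emph{On quaternions and octonions}, A K Peters,
2003.

\bibitem[FKM81]{FKM81}
D.~Ferus, H.~Karcher, and H.-F. M\"unzner, \emph{Cliffordalgebren und neue
isoparametrische Hyperfl\"achen}, Math. Z. \textbf{177} (1981).

\bibitem[GG88]{GG88}
D.~Gromoll and K.~Grove, \emph{The low-dimensional metric foliations of
Euclidean spheres}, J. Differential Geom. \textbf{28} (1988).

\bibitem[GR16]{GR16}
C.~Gorodski and M.~Radeschi, \emph{On homogeneous composed Clifford
foliations}, M\"unster J. Math. \textbf{9} (2016).

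\bibitem[GW07]{GW07}
L.~Guijarro and G.~Walschap, \emph{When is a Riemannian submersion
homogeneous?}, Geom. Dedicata \textbf{125} (2007).

\bibitem[GWZ86]{GWZ86}
H.~Gluck, F.~Warner, and W.~Ziller, \emph{The geometry of the Hopf
fibrations}, Enseign. Math. \textbf{32} (1986).

\bibitem[LR18]{LR18}
A.~Lytchak and M.~Radeschi, \emph{Algebraic nature of singular Riemannian
foliations in spheres}, J. Reine Angew. Math. \textbf{744} (2018).

\bibitem[LW16]{LW16}
A.~Lytchak and B.~Wilking, \emph{Riemannian foliations of spheres}, Geom.
Topol. \textbf{20} (2016).

\bibitem[McC83]{McC83}
K.~McCrimmon, \emph{Quadratic forms permitting triple composition}, Trans.
Amer. Math. Soc. \textbf{275} (1983).

\bibitem[Mol88]{Mol88}
P.~Molino, \emph{Riemannian foliations}, Progress in Mathematics, vol.~73,
Birkh\"auser, 1988.

\bibitem[MR20a]{MR20a}
R.~A.~E. Mendes and M.~Radeschi, \emph{Singular Riemannian foliations and
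their quadratic basic polynomials}, Transform. Groups \textbf{25} (2020).

\bibitem[MR20b]{MR20b}
R.~A.~E. Mendes and M.~Radeschi, \emph{Laplacian algebras, manifold
submetries, and the inverse invariant theory problem}, Geom. Funct. Anal.
\textbf{30} (2020).

\bibitem[MR23]{MR23}
R.~A.~E. Mendes and M.~Radeschi, \emph{Maximality of Laplacian algebras, with
applications to invariant theory}, Ann. Mat. Pura Appl. \textbf{202} (2023).

\bibitem[Rad12]{Rad12}
M.~Radeschi, \emph{Low dimensional singular Riemannian foliations in spheres},
Ph.D. thesis, University of Pennsylvania, 2012.

\bibitem[Rad14]{Rad14}
M.~Radeschi, \emph{Clifford algebras and new singular Riemannian foliations in
spheres}, Geom. Funct. Anal. \textbf{24} (2014).

\bibitem[Tho91]{Tho91}
G.~Thorbergsson, \emph{Isoparametric foliations and their buildings}, Ann. of
Math. \textbf{133} (1991).

\end{thebibliography}

\end{document}
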